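\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cardy}{Cardy}

\title{Convergence of the Cardy--Smirnov map to the Riemann map on general triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smirnov proved that crossing probabilities for critical site percolation on the triangular lattice converge to Cardy's formula. We prove the same for every sequence of planar triangulations with angles bounded below and mesh tending to $0$, after passing to a subsequence and making a quasiconformal change of coordinates. No symmetry, periodicity or randomness is assumed. For stationary ergodic triangulations no subsequence is needed and the change of coordinates is linear.
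\end{abstract}

\section{Introduction}

Rodin \& Sullivan \cite{RS}, confirming a conjecture of Thurston, showed that hexagonal circle packings approximate the Riemann map. Georgakopoulos \& Panagiotis \cite{GP} obtained the corresponding result for the square tilings of Brooks et al.\ \cite{BSST}, whose coordinates are hitting probabilities of random walk. A third discrete Riemann map is made of percolation probabilities. Colour the vertices of a triangulated domain black or white by fair coin tosses, and divide its boundary into three arcs. For each arc, record the probability that a given point is separated from it by a black path joining the other two. These three numbers define the \emph{Cardy--Smirnov map}. Smirnov \cite{Sm} proved that on the triangular lattice it converges to the Riemann map onto an equilateral triangle, and deduced Cardy's formula \cite{Ca}.

The first two maps are understood far beyond lattices: see He \& Schramm \cite{HS} for circle packings, and Binder \& Pechersky \cite{BP} and Bertacco, Gwynne \& Sheffield \cite{BGS} for tilings. The third is expected to be equally universal \cite{LPS}, but Smirnov's proof uses the symmetries of the lattice. Beffara \cite{Be1} analysed the obstruction, and treated triangulations whose faces are subdivided into large pieces of the triangular lattice \cite{Be2}. Holden \& Sun \cite{HoS} proved convergence for uniformly random triangulations, and a recent preprint \cite{OA} announces the annealed Cardy formula for Poisson--Voronoi percolation. For arbitrary triangulations, Benjamini \cite{Ben} conjectured that crossing probabilities are at least coarsely governed by the geometry of a square tiling or circle packing, and Peled \cite{Pe} proved this when the parameter $1/2$ is replaced by a constant close to $1$. We show that exact conformal invariance holds for all non-degenerate triangulations.

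\begin{theorem}\label{informal}
Let $(T_n)$ be any sequence of triangulations of a planar domain with angles bounded below and mesh tending to $0$. There are a subsequence and a quasiconformal map $\phi$ such that the crossing probability of every quadrilateral $Q$ converges to Cardy's formula for $\phi(Q)$. In the coordinate $\phi$, the Cardy--Smirnov maps converge to Riemann maps.
\end{theorem}

The precise statement is Theorem~\ref{main}. Affine images of the triangular lattice show that neither the subsequence nor $\phi$ can be dispensed with. By the ring lemma \cite{RS}, the theorem covers all triangulations of bounded degree, drawn by circle packings whose radii tend to $0$. For stationary ergodic triangulations $\phi$ is linear (Corollary~\ref{ergodic}). In particular, Cardy's formula holds almost surely on the square lattice with random diagonals and on triangulated Penrose tilings. The bound on the angles is used throughout, and we do not settle Benjamini's conjecture for tilings of unbounded degree.

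The proof starts from an exact identity. A \emph{contour} is a black polygon bounding a hole of a white cluster. Number the corners of every triangle $0,1,2$, and put $\tau=e^{2\pi i/3}$. Define $Z_t=\tau^j$ on a contour that uses the side of the triangle $t$ opposite to a white corner $j$, and $Z_t=0$ on all other contours.

\begin{observation}\label{obs}
On every triangulation of the sphere, the functions $Z_t$ are orthogonal with respect to the expected counting measure on contours.
\end{observation}

This is a two-point form of Smirnov's colour switching, and we prove it by a parity argument in the spirit of Khristoforov \& Smirnov \cite{KS}. The measure on contours is a discrete relative of Werner's loop measure \cite{We}.

The integral of a real $1$-form $\alpha$ along a contour is the real part of a linear combination $S[\alpha]$ of the $Z_t$. By orthogonality, the squared norm of $S[\alpha]$ on macroscopic contours converges to a local expression $\int\Phi(\alpha,\alpha)$. The Hermitian form $\Phi$ defines a conformal structure provided that it has rank one, and proving this is the main step. Since the total norm is finite, $S[dx]$ and $S[dy]$ nearly vanish on small macroscopic contours. By cutting contours along a chain of white circuits, we deduce that their imaginary parts are locally line integrals too. Line integrals of exact forms vanish, which forces $\Phi$ to degenerate. Smirnov's argument then finishes the proof. We know \cite{OA} only from its abstract, so we cannot compare methods and make no claim of priority for the intermediate lemmas.

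\section{Preliminaries}

\subsection{Graph theoretic definitions}\label{graphs}

Fix a simply connected domain $\D\subset\C$ and $\theta>0$. Each $T_n$ is a finite triangulation of a closed topological disc in $\C$, with straight edges and all angles at least $\theta$. We assume that every compact subset of $\D$ is covered by $T_n$ for large $n$, and that the diameters of the triangles meeting it tend to $0$ uniformly. Degrees are at most $2\pi/\theta$, and $\diam(t)^2\le C\operatorname{area}(t)$ for every triangle $t$.

Constants $c,C>0$ depend only on $\theta$, and on any further parameters shown as subscripts. Lengths such as $\eps,r,\rho$ are fixed before $n\to\infty$. Our estimates concern compact subsets of $\D$ and hold once the mesh is small compared with these lengths. Joining a new vertex $\infty$ to the boundary of $T_n$ gives a triangulation $\hat T_n$ of the sphere.

Let $K$ be a connected set of vertices in a triangulation of the sphere, with parallel edges allowed. Among the edges with no endvertex in $K$, consider the equivalence relation generated by being sides of a common triangle. Its classes are the \emph{holes} of $K$. We identify a hole $H$ with the union of its edges and of the triangles they enclose. The \emph{rim} of $H$ consists of the triangles with exactly one side in $H$. The opposite vertex of such a triangle is its \emph{apex}, and lies in $K$. These sides form a closed walk $\partial H$, which we orient with $H$ on its left. The vertices of $H$ not on $\partial H$ are \emph{interior}. We write $\diam H$ for the diameter of $\partial H$, which is infinite if $\partial H$ contains an added vertex such as $\infty$. Planarity gives two facts.
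\begin{itemize}
\item[(H1)] Two holes of $K$ share at most two vertices, since three would produce a $K_{3,3}$ minor.
\item[(H2)] The apexes of a hole are joined to each other through vertices of $K$ that have a neighbour outside $K$.
\end{itemize}

\subsection{Complex analytic definitions}

A \emph{quad} $Q$ is a Jordan domain with four boundary points $x_1,\dots,x_4$ in cyclic order. Let $f$ map $Q$ conformally onto an equilateral triangle, sending $x_1,x_2,x_3$ to the corners. Cardy's formula, in Carleson's form, is
$$\Cardy(Q)=\frac{|f(x_4)-f(x_3)|}{|f(x_1)-f(x_3)|}.$$
A \emph{discrete quad} is a subcomplex of $T_n$ that is a closed disc, with four marked boundary vertices. We write $Q_n\to Q$ if the boundary curves, suitably parametrized, converge uniformly together with their marked points. By Rad\'o's theorem \cite[Theorem 2.11]{Po}, the normalized Riemann maps from the unit disc then converge uniformly on the closed disc.

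We use the measurable Riemann mapping theorem and Stoilow factorization \cite[Chapter 5]{AIM} in the following form. Let $\lambda$ be a measurable function on $\D$ with values in a compact subset of the upper half-plane. Then there is a quasiconformal map $\phi$ of $\D$, with distortion depending only on that subset, such that every continuous $F\in H^1_{\rm loc}$ solving $F_x+\lambda F_y=0$ on a subdomain is a holomorphic function of $\phi$.

\subsection{Site percolation}

A \emph{uniform colouring} makes every vertex black or white independently with probability $1/2$. We use the following standard facts \cite{BR}. Increasing events are positively correlated (Harris's inequality). A discrete quad has either a black left--right crossing or a white top--bottom crossing, but not both. The lowest crossing of a quad is determined by the colours on and below it, and the innermost circuit of an annulus by the colours on and inside it. Every triangle just below the lowest black crossing has a third vertex that lies on the bottom side or is joined to it by a white path.

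\section{Construction of the conformal structure}

\subsection{Contours}

In a coloured triangulation of the sphere, a \emph{contour} is a hole of a white cluster. A given hole $H$ is a contour exactly when $\partial H$ is black and its apexes lie in a single white cluster. This event does not depend on the interior vertices of $H$. Once $\partial H$ is black, it is preserved by turning other vertices white. Let $\mu(H)$ be its probability under the uniform colouring. Norms and inner products of functions on holes are those of $L^2(\mu)$.

Number the corners of every triangle by $\Z/3\Z$ in positive order. Set $Z_t(H)=\tau^j$ if $t$ lies in the rim of $H$ with apex $j$, and $Z_t(H)=0$ if $t$ is not in the rim. The next lemma contains Observation~\ref{obs}.

\begin{lemma}\label{orth}
For $t\ne t'$, let $p(j,k)$ be the probability that $t$ and $t'$ lie in the rim of one contour, with apexes $j$ and $k$. Then $p(j,k)$ depends only on $j+k$. Consequently, for all complex numbers $g_t$,
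$$\Big\|\sum_t g_tZ_t\Big\|^2=\frac38\sum_t|g_t|^2 .$$
\end{lemma}

\begin{proof}
The edges of the cubic dual graph that separate different colours form a uniformly random even subgraph. A vertex $t$ on one of its cycles $\Gamma$ has one edge outside $\Gamma$, which we call its leg. Give the leg the number of the opposite corner of $t$. Two triangles lie in the rim of the same hole of a cluster, of either colour, exactly when they lie on a common cycle $\Gamma$ and their legs are joined by a dual path internally disjoint from $\Gamma$. By colour symmetry, $p(j,k)$ is proportional to the number of even subgraphs in which this happens with legs $j$ and $k$.

For each such $\Gamma$ fix one joining path, and take the symmetric difference with it. This is a bijection from the even subgraphs containing $\Gamma$ to the subgraphs containing $\Gamma$ whose odd vertices are $t$ and $t'$. In the latter, the path leaving $t$ by its leg must end at $t'$. Hence $p(j,k)$ is proportional to the number of subgraphs whose only odd vertices are $t,t'$ and in which these are joined by three disjoint paths, one of which matches edge $j$ at $t$ with edge $k$ at $t'$. Three disjoint paths in the sphere reverse the cyclic order, so $p(j,k)=p(j+1,k-1)$.

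This shift multiplies $\tau^{j-k}$ by $\tau^2$. Therefore $\langle Z_t,Z_{t'}\rangle=\sum p(j,k)\tau^{j-k}=0$. Finally, $\|Z_t\|^2=3/8$ is the probability that $t$ has exactly one white corner.
\end{proof}

Let $e_0,e_1,e_2$ be the sides of a triangle $t$ of $T_n$ opposite to its corners, oriented with $t$ on their right. Let $x_t$ be its barycentre. For a complex $1$-form $\alpha$, put
$$g_t^\alpha=\frac23\sum_j\tau^{-j}\alpha_{x_t}(e_j),\qquad S[\alpha]=\sum_tg_t^\alpha Z_t .$$
If $\alpha$ is real, then $\Re(g_t^\alpha\tau^j)=\alpha_{x_t}(e_j)$, because $e_0+e_1+e_2=0$. Thus $\Re S[\alpha](H)$ is a Riemann sum for $\oint_{\partial H}\alpha$. For Riemann integrable $\alpha$ of compact support, Lemma~\ref{orth} gives
\begin{equation}\label{bessel}
\limsup_n\|S[\alpha]\|\le C\|\alpha\|_{L^2}.
\end{equation}
For constant $\alpha$ we also use $S[\alpha](H)$ when $\partial H$ is bounded. If $\alpha$ is constant and real, this number is purely imaginary.

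\subsection{Crossing estimates}

\begin{lemma}\label{rsw}
Let $R$ be a rectangle with side ratio at most $100$. The maximal number of disjoint monochromatic paths crossing $R$ in a given direction has expectation at most $C$. With probability at least $c$, none of the crossings is black.
\end{lemma}

\begin{proof}
Choose a discrete quad, slightly narrower and taller than $R$, such that every crossing of $R$ contains a left--right crossing of it. Let $c_1$ be its lowest monochromatic crossing, and let $c_{k+1}$ be the lowest one strictly above $c_k$. This produces a family $c_1,\dots,c_J$ of disjoint crossings of maximal size. Every monochromatic crossing meets one of them.

Exchanging the colours strictly above $c_k$, or everywhere if $k=0$, preserves all these paths. So, given the paths, their colours are independent and uniform. In particular there is no black crossing with probability $\E2^{-J}\ge2^{-\E J}$, and it suffices to bound $\E J$.

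Join one new vertex $h$ to both the left and the right side, and cone off the two remaining faces to obtain a sphere. Suppose that $h$ is black, $c_k$ is white and $c_{k+1}$ is black. Then the region above the closed curve formed by $h$ and $c_{k+1}$ is a hole of the white cluster of $c_k$.

Let $u$ be a function of the horizontal coordinate that equals $0$ near the left side and $1$ near the right side, with gradient at most $C/\diam R$. On triangles of the quad, choose $g_t$ so that $\Re(g_t\tau^j)$ is the increment of $u$ along $e_j$. Put $g_t=0$ elsewhere. Then $\sum|g_t|^2\le C$, and $|\Re\sum g_tZ_t|=1$ on each of the contours just found. Their expected number is $\E(J-1)^+/8$, so Lemma~\ref{orth} gives $\E J\le C$.
\end{proof}

By duality and Harris's inequality, the annulus $A_x=B(x,2\eps)\setminus B(x,\eps)$ contains a surrounding circuit of a prescribed colour with probability at least $c$. Using disjoint annuli, we get
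\begin{equation}\label{arm}
\Pr\big(\text{a monochromatic path joins }B(x,\eps)\text{ to }\partial B(x,r)\big)\le C(\eps/r)^c.
\end{equation}

\begin{lemma}\label{count}
Let $B$ be a disc of radius $L\eps$, and let $N$ be the number of contours in $\hat T_n$ of diameter at least $\eps$ whose boundary meets $B$. Then $\E N\le C_L$, and $\E[N\mid H\text{ is a contour}]\le C_L$ for every $H$ with $\mu(H)>0$. The expected number of these contours with diameter at least $r$ is at most $C_L(\eps/r)^c$.
\end{lemma}

\begin{proof}
Let $M$ be the least number of vertices meeting every black path of diameter at least $\eps/10$ in the $2\eps$-neighbourhood of $B$. Each such path crosses one of $C_L$ fixed rectangles. So Menger's theorem and Lemma~\ref{rsw} give $\E M\le C_L$. A vertex lies on at most $2\pi/\theta$ contours, whence $N\le CM$. A contour of diameter at least $r$ also requires a black path from outside that neighbourhood to distance $r/3$. This event is independent of $M$, so \eqref{arm} gives the last assertion.

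Now condition on $H$ being a contour. Let $H'\ne H$ be a contour, with white cluster $K'$. If $K'$ is not interior to $H$, then $\partial H'$ shares at most two vertices with $\partial H$, by (H1). If $K'$ is interior to $H$, the same holds unless $H'$ is the hole of $K'$ that contains the cluster of $H$.

Exceptional contours of this last kind belong to distinct white clusters interior to $H$, where the colours are still uniform. Their expected number is bounded by the white version of $\E M$. Every other contour counted by $N$, apart from $H$, contains a black path as in the definition of $M$ that avoids $\partial H$. Off $\partial H$ the conditioning favours white, so Harris's inequality bounds the expected number of these by $C\,\E M$.
\end{proof}

\subsection{The form $\Phi$}

Let $\one_{\ge r}$ be the indicator of the holes of diameter at least $r$. For sequences $U=(U_n)$ and $V=(V_n)$ of functions on the holes in $\hat T_n$, write
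$$\|U\|_*=\lim_{r\downarrow0}\limsup_n\|U_n\one_{\ge r}\|,\qquad
\langle U,V\rangle_*=\lim_{r\downarrow0}\lim_n\langle U_n\one_{\ge r},V_n\rangle ,$$
the latter when the limits exist. Here $r$ runs over the rationals. For a smooth form $\beta$ of compact support, put
$$I[\beta](H)=\oint_{\partial H}\beta=\int_Hd\beta .$$

\begin{lemma}\label{Phi}
There are a subsequence, a universal constant $b\ne0$, and a measurable field $\Phi$ of positive semidefinite Hermitian forms on $\C^2$ with $|\Phi|\le C$, such that
$$\langle S[\alpha],S[\alpha']\rangle_*=\int\Phi(\alpha,\alpha')$$
for all Riemann integrable forms of compact support. Moreover $\Im\Phi(dx,dy)=b$ almost everywhere. For smooth $\beta$ and smooth real $\psi$, both of compact support,
\begin{equation}\label{lines}
\|I[\beta]\|_*\le C\|\beta\|_{L^2},\qquad \langle I[\beta],S[d\psi]\rangle_*=ib\int\beta\wedge d\psi .
\end{equation}
\end{lemma}

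\begin{proof}
By \eqref{bessel} and a diagonal argument, we may assume that the limits in $n$ exist for all $\alpha,\alpha'$ and $r$. The limit in $r$ exists by monotonicity and polarization. The resulting sesquilinear form is bounded on $L^2$.

Suppose that the supports of $\alpha$ and $\alpha'$ are at distance greater than $2r$. The full inner product vanishes by Lemma~\ref{orth}, and no contour of diameter less than $r$ contributes to it. So our form vanishes on forms with disjoint supports. The associated operator therefore commutes with multiplication by indicator functions, and is multiplication by a bounded matrix field $\Phi$.

Let $\alpha,\alpha'$ be smooth and real. For every triangle,
$$\tfrac38\Im\big(g_t^\alpha\,\overline{g_t^{\alpha'}}\big)=b\int_t\alpha_{x_t}\wedge\alpha'_{x_t}.$$
Indeed, both sides are non-zero alternating forms that are invariant under affine maps, which defines $b$. Hence $\Im\langle S[\alpha],S[\alpha']\rangle\to b\int\alpha\wedge\alpha'$.

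Next, cover the support of $\alpha$ by squares of side $r$. On contours of diameter less than $r$ that meet a given square, we may subtract a constant form from $\alpha$ without changing $\Re S[\alpha]$. Applying \eqref{bessel} near each square shows that $\Re S[\alpha]$ has norm $O(r)$ on contours of diameter less than $r$. These contours thus contribute $O(r)$ to $\Im\langle S[\alpha],S[\alpha']\rangle$. This proves $\Im\Phi(dx,dy)=b$.

For real $\beta$, the difference $|\Re S[\beta]-I[\beta]|$ is at most $C_\beta\sum\diam(t)^2$, summed over the rim triangles near the support of $\beta$. This sum is bounded. By \eqref{arm}, the probability that a given triangle is in the rim of a contour of diameter at least $r$ tends to $0$ uniformly. Therefore
\begin{equation}\label{riemann}
\|\Re S[\beta]-I[\beta]\|_*=0 ,
\end{equation}
which gives the first part of \eqref{lines}. As $I[d\psi]=0$, it also gives $\|\Re S[d\psi]\|_*=0$. Hence $\langle I[\beta],S[d\psi]\rangle_*=i\Im\langle S[\beta],S[d\psi]\rangle_*$, which is the second part. Complex $\beta$ follow by linearity.
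\end{proof}

For a rectangle $V$ and $s>0$, let
$$\ell(V,s)=\lim_{r\downarrow0}\lim_n\sum_{\partial H\subset V,\ r\le\diam H<s}\mu(H)\Big(|S[dx](H)|^2+|S[dy](H)|^2\Big).$$
We pass to a further subsequence along which the inner limits exist for all rational data, and we work along it from now on. The inner limit is additive in the interval $[r,s)$, and it is bounded by \eqref{bessel}. So $\ell(V,s)$ is the tail of a convergent series, and
\begin{equation}\label{loss}
\ell(V,s)\to0\qquad\text{as }s\to0 .
\end{equation}

\section{Proof of main result}

We now state Theorem~\ref{informal} precisely. The Cardy--Smirnov map is defined formally in Section~\ref{holo}.

\begin{theorem}\label{main}
Let $(T_n)$ be as in Section~\ref{graphs}. There are a subsequence and a quasiconformal map $\phi$ of $\D$, with distortion bounded in terms of $\theta$, for which the following holds. Whenever discrete quads $Q_n\subset T_n$ converge to a quad $Q$ with $\overline Q\subset\D$,
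$$\Pr\big(\text{a black path in $Q_n$ joins the arcs $x_1x_2$ and $x_3x_4$}\big)\to\Cardy(\phi(Q)).$$
Moreover, the Cardy--Smirnov maps of $(Q_n;x_1,x_2,x_3)$ converge uniformly to $f\circ\phi$ or its complex conjugate, where $f$ maps $\phi(Q)$ conformally onto an equilateral triangle and sends the three marked points to its corners.
\end{theorem}

\subsection{Cutting a contour}

Let $O$ be a rectangle, and write $O^k$ for its $k\eps$-neighbourhood. We cut contours along $\partial O$ using the following auxiliary colourings. They are independent of each other and of the percolation colouring $\omega$.

For $x\in\eps\Z^2$, let $\xi_x$ be a uniform colouring conditioned to have a white circuit surrounding $x$ in $A_x$. Let $W_x$ be the set of vertices on or inside the innermost such circuit. Let $W$ consist of all vertices outside $O^1$, together with the sets $W_x$ for $x\in O^2\setminus O$. Then $W$ is connected. Any vertex of $W$ with a neighbour outside $W$ belongs to some $W_x$, and lies on the circuit of every $W_x$ containing it.

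Let $\xi$ be a uniform colouring conditioned to have a black circuit surrounding $x$ in $A_x$, for every $x$ in a finite subset of $\eps\Z^2$ that includes the points in $O^{35}$. A white path of $\xi$ starting in $O^{31}$ stays within distance $3\eps$ of its starting point.

Let $H$ be a hole of $K$. Enlarge $W$ to $W_H$ by adding all vertices that can be reached from $W$ along $\xi$-white interior vertices of $H$. The \emph{pieces} of $H$ are the connected classes, as in the definition of holes, formed by the edges of $H$ with no endvertex in $W_H$. We keep only those of diameter at least $\eps$, and denote the set of them by $\PP(H)$. If $\partial H$ meets $W$, they are holes of the connected set $K\cup W_H$. Define $\PP_0$ in the same way, with the whole sphere in place of $H$ and $K=\emptyset$.

All pieces lie in $O^1$. The construction has two further properties, the second of which holds when $\diam H\ge10\eps$.
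\begin{itemize}
\item[(P1)] Whether a triangle lies in the rim of a piece, and with which apex, is determined by $H$, $W$ and $\xi$ within distance $8\eps$ of it.
\item[(P2)] In $O$, at distance more than $10\eps$ from $\partial O$, the rims of the pieces together coincide with the rim of $H$.
\end{itemize}
Call a contour \emph{relevant} if its diameter is at least $10\eps$, and its boundary meets $O^{30}$ and is not contained in $O^1$.

\begin{lemma}\label{cut}
Suppose that $\diam O\le L\eps$. Consider any triangulation of the sphere that agrees with $T_n$ on $O^{40}$. Let its colouring $\omega$ be uniform in $O^{40}$ and fixed arbitrarily elsewhere. For every function $F\ge0$ on holes,
$$\E\sum_{H\ \rm relevant}\Big(\sum_{P\in\PP(H)}F(P)\Big)^2\le C_L\sum_{\partial P\subset O^1,\ \diam P\ge\eps}\mu(P)F(P)^2 ,$$
where $\mu$ refers to $\hat T_n$. The same bound holds for $\E\big(\sum_{P\in\PP_0}F(P)\big)^2$.
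\end{lemma}

\begin{proof}
Let $V_H$ be the set of interior vertices of $H$ in $O^{40}$. Call a colouring of $V_H$ \emph{fine} if its white paths starting in $O^{31}$ stay within distance $3\eps$ of their starting points. The restriction of $\xi$ to $V_H$ is fine. Its law has density at most $C_L$ with respect to the uniform one. Indeed, the conditions on annuli disjoint from $O^{40}$ are independent of it, and by Harris's inequality the others have conditional probability at least $1/C_L$.

The pieces of $H$ depend on $\xi$ only through this restriction, and the event that $H$ is a contour is independent of $\omega|_{V_H}$. So, at the cost of a factor $C_L$, we may construct the pieces from $\omega$ instead of $\xi$, and sum only over the relevant $H$ for which $\omega|_{V_H}$ is fine.

No two of these contours have a common piece. Indeed, if distinct contours $H_1,H_2$ share an edge, then their clusters are different and one of them, say that of $H_2$, is interior to the other contour. This cluster meets $O^{31}$ and has diameter at least $9\eps$, which contradicts the fineness of $\omega|_{V_{H_1}}$.

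Define a colouring $\omega'$ of $\hat T_n$ as follows. Take $\omega$ in $O^{40}$ and a new uniform colouring elsewhere. Then, for each grid point $x\in O^2\setminus O$ in turn, overwrite the colours on $W_x$ by those of $\xi_x$. One such operation turns the uniform law into the uniform law conditioned on a white circuit in $A_x$. Hence $\omega'$ has density at most $C_L$.

Every piece $P$ of a relevant contour $H$ is a contour of $\omega'$. To see this, let $K$ be the cluster of $H$. The set $K\cup W_H$ is connected, and each of its vertices that has a neighbour outside it is white in $\omega'$. By (H2), the apexes of $P$ lie in one white cluster. A vertex of $\partial P$ is outside $W$, so it keeps its colour. If it lies on $\partial H$, it is black. Otherwise it is interior to $H$ and adjacent to $W_H$, and it is black because it does not belong to $W_H$.

Let $N$ count the contours of $\omega'$ with diameter at least $\eps$ and boundary in $O^1$. By the Cauchy--Schwarz inequality and the absence of common pieces, the sum to be estimated is at most $N\sum F(P)^2$, where $P$ runs over those same contours. We replace the law of $\omega'$ by the uniform law, losing a factor $C_L$, and apply the conditional bound of Lemma~\ref{count}. The proof for $\PP_0$ is the same, with a single $H$.
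\end{proof}

\subsection{Approximation by line integrals}

Let $O$ be a rational rectangle of width $\kappa\rho$ and height $\rho$, where $\kappa<1$. Let $O^*$ be the concentric square of side $3\rho$, and put $\ell(O)=\ell(O^*,10\rho)$.

\begin{lemma}\label{rigid}
Let $\alpha$ be a constant form with $|\alpha|\le1$. Along some further subsequence, there is a smooth form $\beta$ supported in $O^*$ such that
$$\|S[\one_O\alpha]-I[\beta]\|_*\le\kappa\rho+C_\kappa\,\ell(O)^{1/2}.$$
\end{lemma}

\begin{proof}
We use lengths $\eps\ll r_0\ll\rho$, whose ratios to $\rho$ will depend only on $\kappa$ and $\theta$. Write $X=S[\one_O\alpha]$. A \emph{box} is a square of the grid $\eps\Z^2$ that comes within $10\eps$ of $\partial O$. There are at most $C\rho/\eps$ boxes. Condition $\xi$ on circuits at all grid points of $O^{100}$. For a box $B$, set
$$y_B=\sum_{P\in\PP_0}S[\one_B\alpha](P),\qquad z_B(H)=\sum_{P\in\PP(H)}S[\one_B\alpha](P).$$

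\emph{The form $\beta$.} Let $Q_B$ be the square of side $60\eps$ concentric with $B$. By (P1), the numbers $y_B$ and $z_B(H)$ do not change if $O$ is replaced by $O\cap Q_B$. Lemma~\ref{cut} for that rectangle, together with \eqref{bessel}, gives $\E|y_B|^2\le C\eps^2$. Lemma~\ref{cut} for $O$ itself bounds the sum $\sum_By_B=\sum_{P\in\PP_0}S[\alpha](P)$, and shows that
$$\limsup_n\Big|\sum_B\E y_B\Big|\le C_{\rho/\eps}\,\ell(O)^{1/2}.$$
Pass to a subsequence along which every $\E y_B$ converges. Subtract from these limits their average, obtaining numbers $\tilde y_B$ with $|\tilde y_B|\le C\eps$ and $\sum\tilde y_B=0$. Let $\chi_B$ be a smooth bump function supported in $B$, with integral $1$ and height at most $C\eps^{-2}$. Since the total mass is zero, there is a smooth $\beta$ supported in $O^*$ with
$$d\beta=-\sum_B\tilde y_B\chi_B\,dx\wedge dy .$$

\emph{Contours of diameter less than $r_0$.} If the rim lies in $O$, then $X=S[\alpha]$. These contours contribute at most $C\ell(O)$ to $\|X\|_*^2$. On the others, only triangles within $2r_0$ of $\partial O$ matter, so they contribute at most $C\rho r_0$ by \eqref{bessel}.

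For $I[\beta]$, we may integrate $d\beta$ over the bounded side of the contour. On a contour of diameter between $s$ and $2s$, this gives $|I[\beta]|\le C\min(s,s^2/\eps)$. By Lemma~\ref{count}, the expected number of such contours meeting a box is at most $C\rho\max(s,\eps)/s^2$. Summing over dyadic $s\le r_0$ gives a contribution of at most $C\rho r_0$ to $\|I[\beta]\|_*^2$.

\emph{Contours of diameter at least $r_0$.} If $\partial H$ misses $O^{30}$, both functions vanish. Otherwise, call a box \emph{near} if it is within $15\eps$ of $\partial H$, and \emph{far} if not. For a far box, (P1) gives $z_B(H)=\one_{B\subset H}\,y_B$. If $\partial H\not\subset O^1$, then (P2) yields
\begin{equation}\label{decomp}
X(H)=\sum_{P\in\PP(H)}S[\alpha](P)-\sum_{B\ \rm far}\one_{B\subset H}\,y_B+\sum_{B\ \rm near}\Big(S[\one_{B\cap O}\alpha](H)-z_B(H)\Big).
\end{equation}
We average this identity over the auxiliary colourings and estimate its three terms in $L^2(\mu)$.

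By Lemma~\ref{cut}, the first term has norm at most $C_{\rho/\eps}\ell(O)^{1/2}$ in the limit.

For the third term, fix $B$. If $B$ is near $H$, then $H$ is relevant for both $Q_B$ and $O\cap Q_B$. There is also a black path from the outside of $Q_B^{40}$ to distance $r_0/3$. This last event depends only on colours outside $Q_B^{40}$, and has probability at most $C(\eps/r_0)^c$. Condition on those colours. Apply Lemma~\ref{cut} to $O\cap Q_B$ for $z_B$, and to $Q_B$, using (P2), for the other summand. The part of the third term belonging to $B$ then has norm at most $C\eps(\eps/r_0)^c$. Summing over the boxes gives $C\rho(\eps/r_0)^c$.

The second term differs from $I[\beta](H)$ in two ways. First, $\E y_B$ appears in place of $\tilde y_B$. By Lemma~\ref{count}, this costs at most $C_{\rho/\eps}\ell(O)^{1/2}$ in the limit. Second, the near boxes are missing. Each contributes at most $C\eps$, on a set of contours of $\mu$-measure at most $C(\eps/r_0)^c$. Together they cost $C\rho(\eps/r_0)^c$.

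There remain the contours with $\partial H\subset O^1$. For these,
$$X(H)=S[\alpha](H)-\sum_{B\ \rm near}S[\one_{B\setminus O}\alpha](H).$$
The first term has norm at most $C\ell(O)^{1/2}$, and the sum is estimated as before. All far boxes lie on the unbounded side of $\partial H$, so $|I[\beta](H)|\le\sum_{B\ \rm near}|\tilde y_B|$, which was also estimated above.

Altogether,
$$\|X-I[\beta]\|_*\le C\sqrt{\rho r_0}+C\rho(\eps/r_0)^c+C_{\rho/\eps}\,\ell(O)^{1/2}.$$
Choose $r_0/\rho$ small, and then $\eps/r_0$ small.
\end{proof}

\subsection{Degeneracy of $\Phi$}

\begin{lemma}\label{rank}
We have $\det\Phi=0$ almost everywhere.
\end{lemma}

\begin{proof}
Let $O$ be as above, and let $\Phi_O$ be the average of $\Phi$ over $O$. Since $\Phi_O$ is bounded and positive semidefinite, and $\Im\Phi_O(dx,dy)=b$, its diagonal entries lie between $c$ and $C$. Let $\alpha$ be a constant form with $|\alpha|=1$ and $\Phi_O(\alpha,dx)=0$. Then $\Phi_O(\alpha,\alpha)\ge c\det\Phi_O$. Put $X=S[\one_O\alpha]$, take $\beta$ from Lemma~\ref{rigid}, and write $\delta=\|X-I[\beta]\|_*$.

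Let $V$ be the concentric open square of side $5\rho$, and let $\psi\in C_c^\infty(V)$ be real with $\|d\psi\|_{L^2}\le1$. By the choice of $\alpha$,
$$|\langle X,S[d\psi]\rangle_*|=\Big|\int_O\Phi(\alpha,d\psi)\Big|\le C\Big|\int_O\partial_y\psi\Big|+C\|\Phi-\Phi_O\|_{L^2(O)}.$$
The integral of $\partial_y\psi$ is the difference between the integrals of $\psi$ over the two short sides of $O$. The means of $\psi$ over two segments of length $\kappa\rho$ at distance $\rho$ differ by at most $C\sqrt{\log(2/\kappa)}$. So \eqref{lines} gives
$$\Big|\int\beta\wedge d\psi\Big|\le C\Delta,\qquad\text{where }\Delta=\kappa\rho\sqrt{\log(2/\kappa)}+\|\Phi-\Phi_O\|_{L^2(O)}+\delta .$$

Decompose $\beta$ orthogonally in $L^2(V)$ as $du+{*dv}$, with $u\in H^1_0(V)$ and $v\in H^1(V)$ of mean zero. Then $\|dv\|_{L^2}^2=|\int\beta\wedge d\bar v|$. In this integral we may multiply $v$ by a cutoff function equal to $1$ on $O^*$. By the Poincar\'e inequality, this increases its energy by at most a constant factor. Hence $\|dv\|_{L^2}\le C\Delta$.

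Since $I$ vanishes on exact forms, \eqref{lines} gives $\|I[\beta]\|_*\le C\Delta$. Thus $\|X\|_*\le C\Delta$. But $\|X\|_*^2=|O|\,\Phi_O(\alpha,\alpha)$ and $|O|=\kappa\rho^2$, so
$$|O|\det\Phi_O\le C\kappa\log(2/\kappa)\,|O|+C\int_O|\Phi-\Phi_O|^2+C_\kappa\,\ell(O).$$

Sum this over a tiling of a small rational square $V_0$ by translates of $O$. The squares $O^*$ overlap at most $C_\kappa$ times. So the last terms add up to at most $C_\kappa\ell(V_1,10\rho)$, where $V_1$ is a slightly larger square. Let $\rho\to0$. The averages $\Phi_O$ converge to $\Phi$ in $L^2(V_0)$, and \eqref{loss} applies. We obtain
$$\int_{V_0}\det\Phi\le C\kappa\log(2/\kappa)\,|V_0| .$$
Now let $\kappa\to0$.
\end{proof}

Put $\lambda=\Phi(dy,dx)/\Phi(dx,dx)$. By Lemma~\ref{rank}, the form
$$\alpha_0=dy-\lambda\,dx$$
is null for $\Phi$ almost everywhere. The function $\lambda$ is bounded, and $\Im\lambda=-b/\Phi(dx,dx)$ has constant sign and is bounded away from $0$. Let $\phi$ be the quasiconformal map associated with whichever of $\lambda$ and $\bar\lambda$ takes values in the upper half-plane.

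\subsection{Convergence to a holomorphic map}\label{holo}

Let $Q_n\to Q$ be as in Theorem~\ref{main}. The points $x_1,x_2,x_3$ divide $\partial Q_n$ into three arcs $\mathcal A_0,\mathcal A_1,\mathcal A_2$, where $\mathcal A_0=x_1x_2$. Join a new vertex $v_j$ to all of $\mathcal A_j$, and join the $v_j$ to each other. This produces a triangulation of the sphere with outer triangle $t_\infty=v_0v_1v_2$. We number the arcs so that these corners are in positive order.

Colour $Q_n$ uniformly, make $v_j$ white, and make the other two new vertices black. Let $\gamma_j$ be the contour with $t_\infty$ in its rim. Define
$$h_j^n(z)=\Pr(z\in\gamma_j),\qquad F_n=\sum_j\tau^jh_j^n .$$
This $F_n$ is the Cardy--Smirnov map.

\begin{lemma}\label{conv}
Every subsequence has a further subsequence along which the $h_j^n$ converge uniformly to continuous functions $h_j$ on $\overline Q$. The function $F=\sum\tau^jh_j$, or its conjugate, is a holomorphic function of $\phi$ in $Q$.
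\end{lemma}

\begin{proof}
We compare functions on $Q_n$ and $Q$ through their Riemann maps. By Rad\'o's theorem, nearby points $z,z'$ are joined in $Q_n$ by a curve of small diameter, uniformly in $n$. If $\gamma_j$ contains only one of them, then $\partial\gamma_j$ meets this curve. From there a white path leads to $\mathcal A_j$, and black paths lead to the other two arcs. One of the three arcs is at a distance bounded below. So \eqref{arm} gives asymptotic equicontinuity, and the Arzel\`a--Ascoli argument gives the first assertion.

Let $\alpha$ be smooth and real, with compact support in $Q$. By Stokes' theorem, $\int h_j^n\,d\alpha=\E I[\alpha](\gamma_j)$. As in the proof of \eqref{riemann}, this equals $\Re\E S[\alpha](\gamma_j)+o(1)$. Apply Lemma~\ref{orth} to $t$ and $t_\infty$: the probability that $t$ lies in the rim of $\gamma_j$ with apex $k$ depends only on $j+k$. Hence $\E S[\alpha](\gamma_j)=\tau^{-j}\E S[\alpha](\gamma_0)$. Since $\sum_j\tau^j\Re(\tau^{-j}w)=\frac32w$ for all $w\in\C$, we get
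$$\int F\,d\alpha=\frac32\lim_n\E S[\alpha](\gamma_0).$$
By linearity this also holds for complex $\alpha$.

Fix a square $O$ with $\overline O\subset Q$, and a small $\eps$. Suppose that $\alpha$ is supported in $O$, at distance more than $10\eps$ from $\partial O$. Then either $S[\alpha](\gamma_0)=0$, or $\gamma_0$ is relevant and, by (P2), $S[\alpha](\gamma_0)$ is the sum of $S[\alpha]$ over its pieces. Lemma~\ref{cut} therefore gives
$$\Big|\int F\,d\alpha\Big|^2\le C_{O,\eps}\|S[\alpha]\|_*^2=C_{O,\eps}\int\Phi(\alpha,\alpha).$$
As $\Phi$ is bounded, it follows that $F\in H^1_{\rm loc}(Q)$. The left side then equals $|\int\alpha\wedge dF|^2$, and the inequality extends by density to $\alpha\in L^2$. Taking $\alpha=\psi\alpha_0$ for test functions $\psi$ shows that $\alpha_0\wedge dF=0$, that is, $F_x+\lambda F_y=0$. Stoilow factorization completes the proof.
\end{proof}

\subsection{Boundary behaviour}

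From here on we follow Smirnov \cite{Sm}. Let $\Delta_0$ be the triangle with corners $1,\tau,\tau^2$.

\begin{lemma}\label{boundary}
The map $F$ sends the limit of each arc $\mathcal A_j$ into the side of $\Delta_0$ opposite to $\tau^j$. The crossing probability of $Q_n$ converges to $1-h_0(x_4)$.
\end{lemma}

\begin{proof}
Let $z$ be a point of $\mathcal A_j$, and let $k,l$ be the other two indices. Consider the triangle containing $v_j$ and the boundary edge at $z$. It never belongs to $\gamma_j$. It belongs to $\gamma_k$ exactly when no white path joins $\mathcal A_k$ to the part of $\mathcal A_j$ between that edge and $\mathcal A_l$. The same holds with $k$ and $l$ exchanged.

By duality and colour symmetry, the probabilities of these two white crossings add up to $1+o(1)$. The error comes from the common edge, and is controlled by \eqref{arm}, as is the difference between this triangle and its neighbour in $Q_n$. Thus $h_j=0$ and $h_k+h_l=1$ on the arc, which proves the first assertion. Taking $k=0$ and $z=x_4$, and exchanging the colours, gives the second.
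\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{conv}, the function $F\circ\phi^{-1}$ or its conjugate is holomorphic in $\phi(Q)$ and continuous on the closure. By Lemma~\ref{boundary}, it maps the boundary into $\partial\Delta_0$ with degree $\pm1$, and sends the three marked points to the corners. The argument principle shows that it is a conformal bijection onto the interior of $\Delta_0$. This determines $F$, so $F_n$ converges along the whole subsequence that defines $\Phi$.

We have $F(x_3)=1$. Along the arc from $x_3$ to $x_1$ we have $F=h_0+(1-h_0)F(x_1)$. Therefore
$$1-h_0(x_4)=\frac{|F(x_4)-F(x_3)|}{|F(x_1)-F(x_3)|}=\Cardy(\phi(Q)).$$
The subsequence and the map $\phi$ were chosen independently of $Q$, so the theorem follows.
\end{proof}

Since $\Phi$ is explicit, $\phi$ can be identified when the triangulation is statistically homogeneous.

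\begin{corollary}\label{ergodic}
Let $T$ be a random triangulation of the plane with angles at least $\theta$ and edge lengths at most $1$. Suppose that its law is invariant and ergodic under translations. Then there is a deterministic linear map $\phi$ such that, almost surely, the conclusions of Theorem~\ref{main} hold for $\delta T$ as $\delta\to0$, for all quads and without passing to a subsequence. If the law of $T$ is also invariant under a rotation of order at least $3$, then $\phi$ can be taken to be the identity.
\end{corollary}

\begin{proof}
By \eqref{arm}, all clusters in $T$ are finite, so contours and $\mu$ can be defined in $T$ itself. Given $\delta_n\to0$, take for $T_n$ discs in $\delta_nT$ so large that using $\hat T_n$ instead changes the inner products of Lemma~\ref{Phi} by $o(1)$.

Define two stationary random measures whose values are Hermitian forms on constant $1$-forms. The first places the mass $\frac38g_t^\alpha\overline{g_t^{\alpha'}}$ at each barycentre $x_t$. The second places the mass $\mu(H)S[\alpha](H)\overline{S[\alpha'](H)}$ at the lexicographically first vertex of each $\partial H$. Let $m$ and $m'$ be their intensities. The first is finite, and Lemma~\ref{orth}, applied in large squares, gives $m'\le m$.

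Let $\alpha$ be smooth. On contours of diameter less than $r$, replacing $\alpha$ by its value at the first vertex changes $S[\alpha]$ by $O(r)$ in norm, by \eqref{bessel}. In the unscaled triangulation these are the contours of diameter less than $r/\delta_n$. Their contribution to the second measure lies between that of the contours of diameter less than a fixed $R$ and that of all contours. Apply the ergodic theorem to both, and let $R\to\infty$. It follows that, almost surely, $\Phi=m-m'$ for every sequence $\delta_n$.

So $\lambda$ is a deterministic constant, and $\phi$ can be taken linear. Under the additional assumption, the null line of $\Phi$ is invariant under the rotation. It is then spanned by $dz$ or $d\bar z$, so $\lambda=\pm i$.
\end{proof}

The last case includes the square lattice with independent uniformly chosen diagonals, after a uniform random shift. It also includes almost every Penrose rhombus tiling with its short diagonals added.

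\end{document}
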